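\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{ex*}{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbf E}
\newcommand{\M}{\mathbf M}
\newcommand{\LL}{\mathbf L}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bet}{\boldsymbol\eta}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\bal}{\boldsymbol\alpha}

\title[Mixing values of $E$-functions and $M$-functions]
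{A Liouville-type inequality mixing values of $E$-functions and Mahler $M$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an algebraic independence measure, with an exponent of optimal order,
for numbers built from both values of Siegel $E$-functions and values of Mahler
$M$-functions, with arbitrary bases and algebraic points. Every number that is
algebraic over the field generated by all these values, and transcendental over
the $M$-values, is an $S$-number. No number algebraic over this field is a
$U$-number. The first statement remains true when expansions of linear
complexity, lacunary series and automatic continued fractions are added to the
$M$-values. For instance, $e+\sum 2^{-2^n}$ and $e+\sum 10^{-n!}$ are $S$-numbers.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We view the field $\Qb$ of algebraic numbers inside $\C$. An \emph{$E$-function}
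is a series $\sum a_nz^n/n!\in\Qb[[z]]$ that solves a nonzero linear differential
equation over $\Qb(z)$, and for which the conjugates of $a_n$ and a common
denominator of $a_0,\ldots,a_n$ grow at most exponentially. An
\emph{$M$-function} is a series $f\in\Qb[[z]]$ such that, for some integer
$q\ge2$, the series $f(z),f(z^q),f(z^{q^2}),\ldots$ are linearly dependent over
$\Qb(z)$. The exponential function and the Bessel function $J_0$ belong to the
first class. The second one contains $\sum z^{2^n}$ and the generating series of
every automatic sequence.

We write $\E$ for the ring of values of $E$-functions at algebraic points. We
write $\M$ for the ring generated by the values of all $M$-functions, for all
$q$, at all algebraic points where they are defined. Each ring has a well
developed quantitative theory, but these theories have been built separately.
This paper deals with numbers that involve both.

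A transcendental number $\xi$ is an \emph{$S$-number} if there is a constant
$C_1$ such that $|P(\xi)|\ge C_2(d)H(P)^{-C_1d}$ for all nonzero $P\in\Z[X]$ of
degree at most $d$, with $C_2(d)>0$. Here $H(P)$ is the largest modulus of a
coefficient of $P$. Up to the value of $C_1$, no number satisfies a better
inequality. The simplest case of our results is the following one.

\begin{thm}\label{thm:sum}
Let $\theta\in\E$ be transcendental. Let $\eta$ be an element of $\M$, or a real
number whose expansion in some integer base has linear complexity, or a real
number whose continued fraction expansion is automatic. Then $\theta+\eta$ is an
$S$-number.
\end{thm}

The number $\eta$ may itself be a Liouville number. Theorem~\ref{thm:sum} comes
from a general inequality, which we first state for $\M$.

\begin{thm}\label{thm:EM}
Let $\xi_1,\ldots,\xi_m$ be algebraic over the field generated by $\E$ and $\M$.
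For every $d\ge1$, there are positive real numbers $C(d)$ and $C_2(d)$ such that
every $P\in\Z[X_1,\ldots,X_m]$ of degree at most $d$ satisfies
\begin{equation}\label{eq:alt}
P(\xi_1,\ldots,\xi_m)=0\quad\text{or}\quad
|P(\xi_1,\ldots,\xi_m)|\ge C_2(d)\,H(P)^{-C(d)}\,.
\end{equation}
If $\xi_1,\ldots,\xi_m$ have the same transcendence degree $t$ over $\Q$ and over
$\M$, one can take $C(d)=C_1d^{\,t}$, where $C_1$ does not depend on $d$.
\end{thm}

By the pigeonhole principle, the order $d^{\,t}$ is best possible. Note that $t$
is attached to the numbers $\xi_i$ themselves, and not to the functional
equations behind them.

The proof uses neither elimination theory nor the Subspace Theorem. It rests on
a separation principle. Consider a linear combination of linearly independent
elements of $\E$, whose coefficients are polynomials in $M$-values. The
principle says that it can be very small only if all its coefficients are small.
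On the side of $E$-functions, we prove a form of Dirichlet's theorem for
arbitrary matrices over $\E$, in which the small vectors span a subspace that
does not depend on their size. On the side of $M$-functions, a count of
dimensions provides a suitable matrix. This count needs no functional equation,
and so it applies to a ring much larger than $\M$.

Section~\ref{sec:statements} describes earlier work, introduces this larger ring
and states our results in full. The separation principle is proved in
Section~\ref{sec:sep}, and the measures are derived from it in
Section~\ref{sec:main}. Section~\ref{sec:examples} treats the examples.
Section~\ref{sec:class} gives the consequences for Mahler's classification,
including Theorem~\ref{thm:sum}. An application to expansions of real numbers is
given in Section~\ref{sec:last}.

\section{Statement of Theorems~\ref{thm:main}, \ref{thm:disj} and
\ref{thm:sep}}\label{sec:statements}

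We first describe what is known for each ring. Measures for values of
algebraically independent $E$-functions forming a solution of a differential
system go back to Lang; see \cite{Sh89}. Fischler and Rivoal \cite{FR24} proved
that $\E$ contains no Liouville number. Building on work of Chudnovsky
\cite{Ch84} and Zudilin \cite{Zu95}, they also showed in \cite{FR23} that
irrational values of $E$-functions in $\Q[[z]]$ at rational points have
irrationality exponent $2$.

Adamczewski and Faverjon obtained \eqref{eq:alt} in two cases: when all $\xi_i$
lie in $\E$ \cite{AF25}, and when they are values of $M$-functions with a common
base $q$ at a common point \cite{AF26}. Their exponent is $C(d)=C_1d^\tau$, where
$\tau$ is the transcendence degree of the whole differential or difference field
generated by the underlying functions. This gives $S$-numbers only when
$\tau=1$. They conjecture in \cite{AF25} that every transcendental value of an
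$E$-function or of an $M$-function at an algebraic point is an $S$-number. For
$M$-values attached to different bases and points, they proved a qualitative
linear disjointness theorem \cite{AF26b}. None of these works considers
polynomials that involve both kinds of values.

We now isolate the property of $M$-values that we use. Let $h$ denote the
absolute logarithmic Weil height, and let $\K\subset\C$ be a number field. A
\emph{small sequence} is a sequence of points $t_n\in\K^r$ whose coordinates
satisfy $|t_{n,i}|\le e^{-n}$ and $h(t_{n,i})=O(n)$ for large $n$.

\begin{defi}\label{def:L}
A complex number $\eta$ belongs to $\LL_0$ if there are a number field $\K$, a
small sequence $(t_n)$, an integer $\kappa\ge0$ and a convergent power series
$G\in\K[[X_1,\ldots,X_r]]$ such that, for all large $n$,
\[
\eta=3^{\kappa n}G(t_n)\,.
\]
It belongs to $\LL$ if there are $\K$, $(t_n)$ and $\kappa$ as above, and
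$\alpha_1,\ldots,\alpha_s\in\K$ with $0<|\alpha_i|<1$, with the following
property. For every $T>0$ there is an integer $J$ such that, for all large $n$,
\begin{equation}\label{eq:L}
\Bigl|\eta-3^{\kappa n}\sum_{j=1}^Jc_{j,n}\,\bal^{m_{j,n}}\,t_n^{\nu_{j,n}}\Bigr|
\le e^{-Tn}\,,
\end{equation}
where $c_{j,n}\in\K$, $h(c_{j,n})=o(n)$, $m_{j,n}\in\N^s$, $\nu_{j,n}\in\N^r$ and
$|\nu_{j,n}|\le J$.
\end{defi}

One can enlarge $\K$, concatenate the tuples $t_n$ and $\bal$, and increase
$\kappa$ after adding $3^{-n}$ to the coordinates of $t_n$. Hence finitely many
elements of $\LL$, or of $\LL_0$, can be described with the same data, and both
sets are $\Qb$-algebras. Truncating $G$ shows that $\LL_0\subset\LL$.

A sequence has \emph{linear complexity} if it has $O(n)$ distinct blocks of
length $n$. We refer to \cite{AS03} for automatic sequences and to \cite{DHS99}
for linearly recurrent sequences.

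\begin{prop}\label{prop:examples}
The following holds.
\begin{itemize}
\item[\rm(a)] $\M\subset\LL_0$.
\item[\rm(b)] Let $(a_i)$ be a sequence of algebraic numbers with linear
complexity, and let $\alpha\in\Qb$, $0<|\alpha|<1$. Then
$\sum a_i\alpha^i\in\LL$.
\item[\rm(c)] Let $(u_k)$ be a sequence of positive integers with
$\liminf u_{k+1}/u_k>1$. Let $\alpha$ and the numbers $c_k$ lie in a number
field, with $0<|\alpha|<1$ and $h(c_k)=o(u_k)$. Then $\sum c_k\alpha^{u_k}\in\LL$.
\item[\rm(d)] A continued fraction $[0;a_1,a_2,\ldots]$ belongs to $\LL_0$ if
$(a_i)$ is automatic, and to $\LL$ if $(a_i)$ is linearly recurrent.
\end{itemize}
\end{prop}

In view of (a), Theorem~\ref{thm:EM} is contained in our main result.

\begin{thm}\label{thm:main}
Let $\bet$ be a finite tuple of elements of $\LL$, and let
$\bxi=(\xi_1,\ldots,\xi_m)$ be a tuple of numbers that are algebraic over
$\Q(\E,\bet)$.
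\begin{itemize}
\item[\rm(i)] If $\bxi$ has the same transcendence degree $t$ over $\Q$ and over
$\Q(\bet)$, then \eqref{eq:alt} holds with $C(d)=C_1d^{\,t}$.
\item[\rm(ii)] If the coordinates of $\bet$ lie in $\LL_0$, then \eqref{eq:alt}
holds for some $C(d)$, with no further assumption.
\end{itemize}
\end{thm}

The assumption in (i) is often easy to check, thanks to the following by-product
of the proof.

\begin{thm}\label{thm:disj}
The rings $\E$ and $\LL$ are linearly disjoint over $\Qb$.
\end{thm}

Both theorems follow from the separation principle. Let $\bth$ and $\bet$ be
finite tuples in $\E$ and $\LL$, respectively. We say that a number field $\K$
is \emph{adapted} to $(\bth,\bet)$ if the following three conditions hold:
\begin{itemize}
\item each $\theta_i$ is the value at $1$ of an $E$-function in $\K[[z]]$;
\item each $\eta_i$ satisfies Definition~\ref{def:L} over $\K$;
\item $\K$ is algebraically closed in $\K(\bth)$.
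\end{itemize}
Such fields exist. Indeed, take $\K_0$ satisfying the first two conditions, and
let $\K$ be its algebraic closure in the finitely generated field $\K_0(\bth)$.
Below, $|\cdot|$ also denotes the maximum norm.

\begin{thm}\label{thm:sep}
Let $\K$ be adapted to $(\bth,\bet)$. There is a constant $C$ with the following
property. Let $D,g,d\ge1$ be integers and set $\Delta=gD+d$. Let
$\omega_1,\ldots,\omega_p\in\K[\bth]$ be linearly independent over $\K$. Let
$\Lambda_1,\ldots,\Lambda_p$ be polynomials of degree at most $g$ in $D$
variables, whose coefficients are polynomials over $\K$ of degree at most $d$ in
$\bet$. Then, for all sufficiently large $H$ and all $\bx\in\Z^D$ with
$|\bx|\le H$,
\[
\max_e|\Lambda_e(\bx)|\ge H^{-\Delta}\quad\Longrightarrow\quad
\Bigl|\sum_{e=1}^p\omega_e\Lambda_e(\bx)\Bigr|\ge H^{-C\Delta}\,.
\]
\end{thm}

The threshold for $H$ depends on all the data, while $C$ depends only on $\K$
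and $\bet$.

\section{Proof of Theorem~\ref{thm:sep}}\label{sec:sep}

We let $\Z_\K$ denote the ring of integers of $\K$. For a vector $\bw$ over
$\K$, we let $\|\bw\|$ denote the largest modulus of a conjugate of one of its
coordinates.

\subsection{Small vectors for a matrix of $E$-values}

\begin{prop}\label{prop:E}
Let $a\ge1$ and $b\ge3a$. Let $\Phi$ be an $a\times b$ matrix whose entries are
values at $1$ of $E$-functions in $\K[[z]]$. There is a nonzero subspace
$W\subset\K^b$ such that, for every sufficiently large $Q$, the space $W$ is
spanned by vectors $\bw\in\Z_\K^b$ with
\[
\|\bw\|\le Q\qquad\text{and}\qquad|\Phi\bw|\le Q^{1-b/(3a)}\,.
\]
\end{prop}

The point is that $W$ does not depend on $Q$. Our construction is a variant of
Chudnovsky's graded Pad\'e approximation \cite{Ch84,Zu95,FR23}. The zero estimate
of Fischler and Rivoal \cite{FR23} involves a nondegeneracy condition, which has
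to be checked. Here we pass to a submodule on which such a condition holds by
construction, as with the filtrations of Faltings and W\"ustholz \cite{FW94}. The
rest of the argument is that of Siegel and Shidlovskii \cite[Chap.~3]{Sh89}.

\begin{proof}
Set $\mathcal O=\K[z,1/z]$.

\smallskip
\emph{Step 1: a differential module.}
By Andr\'e's theorem \cite{An00}, every $E$-function is annihilated by a monic
differential operator with coefficients in $\Qb[z,1/z]$. If the function lies in
$\K[[z]]$, we can apply a $\K$-linear projection $\Qb\to\K$ to the coefficients
and get such an operator over $\mathcal O$. Hence there is a column $f=(f_k)$ of
$E$-functions in $\K[[z]]$ such that $f'=Af$, where $A$ has entries in
$\mathcal O$, and such that each entry of $\Phi$ is a coordinate of $f(1)$.

Let $Y$ be the matrix over $\K[[z-1]]$ defined by $Y'=-YA$ and $Y(1)=I$. It
converges for $|z-1|<1$, and $Y(z)f(z)=f(1)$ on this disk. Let $\mathcal R_N$ be
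the $\mathcal O$-module generated by the monomials of degree at most $N$ in the
entries of $Y$. It is finitely generated and torsion-free, hence free, and it is
stable under differentiation. Its rank grows at most polynomially with $N$. We
can thus fix $N$ such that
$\operatorname{rk}\mathcal R_{N+1}\le2\operatorname{rk}\mathcal R_N$.

Let $\Theta$ be the matrix obtained from $\Phi$ by replacing each entry $f_l(1)$
with
\[
\sum_kY_{lk}\otimes f_k\in\mathcal R_1\otimes_{\mathcal O}\K((z))\,.
\]
These tensors have derivative zero. Therefore the $\mathcal O$-linear map
\[
\Psi:\mathcal R_N^b\longrightarrow\mathcal R_{N+1}^a\otimes_{\mathcal O}\K((z))\,,
\qquad p\longmapsto\Theta p\,,
\]
commutes with differentiation. Fix a basis $(g_i)$ of $\mathcal R_{N+1}^a$ and
write $\Psi(p)=\sum_ig_i\otimes R_i(p)$. Each $R_i(p)$ is an $\mathcal O$-linear
combination of the $f_k$, and
\begin{equation}\label{eq:Phi}
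\Phi\,p(z)=\sum_ig_i(z)\,R_i(p)(z)\qquad(|z-1|<1)\,.
\end{equation}

\smallskip
\emph{Step 2: the choice of $W$.}
Call a submodule $\mathcal N\subset\mathcal R_N^b$ \emph{admissible} if it is
nonzero and stable under differentiation. Let $r(\mathcal N)$ be its rank, and
let $s(\mathcal N)$ be the dimension of the $\K((z))$-span of $\Psi(\mathcal N)$.
Among the admissible modules for which $s(\mathcal N)/r(\mathcal N)$ is minimal,
choose one, say $\mathcal N$, of minimal rank. Write $r=r(\mathcal N)$ and
$s=s(\mathcal N)$. Comparing with $\mathcal R_N^b$ gives $s/r\le2a/b$. Set
\[
W=\{p(1):p\in\mathcal N\}\subset\K^b\,.
\]
A nonzero element of $\mathcal N$ has a derivative that does not vanish at $1$,
so $W\ne0$. If $s=0$, then $\Phi W=0$ by \eqref{eq:Phi} and we are done.

Assume that $s\ge1$, and set $L=r/s\ge b/(2a)$. If an admissible module has
invariants $r'<r$ and $s'$, then $s'L>r'$. There are finitely many such pairs.
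We fix $\varepsilon>0$ so small that
\begin{equation}\label{eq:eps}
s'(L-\varepsilon)>r'\ \text{ for all these pairs},\qquad
\frac{L-1-4r\varepsilon}{1+3r\varepsilon}>\frac b{3a}-1\,.
\end{equation}

\smallskip
\emph{Step 3: Siegel's lemma.}
Let $e_1,\ldots,e_r$ be a basis of $\mathcal N$. After multiplying it by a power
of $z$, we may assume that the entries of the matrix $\psi=(R_i(e_k))_{i,k}$ are
$E$-functions. This matrix has rank $s$, and we select $s$ independent rows.

Let $n$ be large and set $\sigma=\lfloor(L-\varepsilon)n\rfloor$. Implied
constants will not depend on $n$. We look for
\[
p=\sum_{k=1}^r\Bigl(\sum_{j=0}^nc_{kj}\frac{n!}{j!}z^j\Bigr)e_k
\]
such that the $s$ selected series $R_i(p)$ vanish at $0$ to order at least
$\sigma$. This is a system of at most $(r-s\varepsilon)n$ equations in $r(n+1)$
unknowns. Multiply the equation given by the coefficient of $z^m$ by $m!/n!$ and
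clear denominators. The coefficients of the system are then algebraic integers
whose conjugates are bounded by $e^{O(n)}$. Siegel's lemma gives a nonzero
solution with $c_{kj}\in\Z_\K$ and $\|c_{kj}\|\le e^{O(n)}$.

The other rows of $\psi$ are fixed $\K((z))$-linear combinations of the selected
ones. Hence all the series $R_i(p)$ have order at least $\sigma-O(1)$. Their
$m$th Taylor coefficients are bounded by $e^{O(n+m)}n!/m!$, so that
\begin{equation}\label{eq:rem}
|R_i(p)(z)|\le e^{O(n)}\,n!/\sigma!\qquad(|z|\le3/2)\,.
\end{equation}

\smallskip
\emph{Step 4: the zero estimate.}
The derivatives of $p$ generate an admissible submodule of $\mathcal N$, with
invariants $r'\le r$ and $s'\ge1$. Let $M$ be the $r\times r'$ matrix of the
coordinates of $p,p',\ldots,p^{(r'-1)}$. It has rank $r'$. Its entries are
Laurent polynomials with exponents between $-O(1)$ and $n+O(1)$. Since $\Psi$
commutes with differentiation, the entries of $\psi M$ have order at least
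$\sigma-O(1)$ at $0$. Let $M_0$ be an invertible $r'\times r'$ submatrix of $M$,
and set $B=MM_0^{-1}$.

We claim that the entries of $B$ are rational functions of bounded degree. In
coordinates, differentiation on $\mathcal N$ reads $x\mapsto x'+\Gamma x$, with
$\Gamma$ a matrix over $\mathcal O$. The column space of $M$ is stable under
this map. Over the field of meromorphic germs at $1$, it is therefore spanned by
$r'$ solutions of $x'=-\Gamma x$. By Cramer's rule, each entry of $B$ is a
quotient of two elements of a fixed finite-dimensional complex vector space
$\mathcal V$, namely the span of the minors of a fundamental matrix. In a fixed
basis of the $\C(z)$-span of $\mathcal V$, the elements of $\mathcal V$ have
coordinates of bounded degree. A rational quotient of two such elements is a
quotient of two of their coordinates. This proves the claim.

The matrix $\psi B$ has rank $s'$. Let $\mu$ be one of its nonzero minors of size
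$s'$. By the claim, the product of $\mu$ with some nonzero polynomial lies in a
fixed finite-dimensional subspace of $\K[[z]]$. Hence the order of $\mu$ at $0$
is bounded above. Complete the corresponding $s'$ rows of $\psi B$ with unit rows
to get a square matrix $S$ with $\det S=\pm\mu$. Then $s'$ rows of $SM_0$ are rows
of $\psi M$, and the others are rows of $M_0$. It follows that
\[
s'\sigma-O(1)\le\operatorname{ord}_0\det M_0\le r'n+O(1)\,.
\]
For large $n$, \eqref{eq:eps} forces $r'=r$, and hence $s'=s$.

The Laurent polynomial $\det M$ therefore has exponents between
$(r-s\varepsilon)n-O(1)$ and $rn+O(1)$. So its order $j_0$ at $z=1$ is at most
$s\varepsilon n+O(1)$. Differentiate the identity
\[
p\wedge p'\wedge\cdots\wedge p^{(r-1)}=\det M\cdot e_1\wedge\cdots\wedge e_r
\]
$j_0$ times in $\bigwedge^r\mathcal N$, and reduce modulo $z-1$. We find that the
coordinate vectors of the $p^{(j)}$, $j<r+j_0$, span $\K^r$ at $z=1$. For large
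$n$, the vectors $p^{(j)}(1)$ with $j\le2r\varepsilon n$ thus span $W$.

\smallskip
\emph{Step 5: estimates.}
Since $\Gamma$ has entries in $\mathcal O$, there is an integer $c\ge1$ such that
$c^{j+1}e_k^{(j)}(1)$ is integral for all $j$, and we have
$\|e_k^{(j)}(1)\|\le e^{O(j+1)}j!$. For $j\le2r\varepsilon n$, the vector
$\bw_j=c^{j+1}p^{(j)}(1)$ is then integral, with $\|\bw_j\|\le e^{O(n)}n!\,j!$. By
\eqref{eq:Phi}, \eqref{eq:rem} and Cauchy's inequality,
$|\Phi\bw_j|\le e^{O(n)}j!\,n!/\sigma!$. Hence, for large $n$,
\[
\log\|\bw_j\|\le(1+3r\varepsilon)\,n\log n\,,\qquad
\log|\Phi\bw_j|\le-(L-1-4r\varepsilon)\,n\log n\,.
\]
Take the largest $n$ such that $(1+3r\varepsilon)n\log n\le\log Q$. The result
follows from the second condition in \eqref{eq:eps}.
\end{proof}

\subsection{A valuation on sequences}\label{sec:val}

Let $(n_j)$ be a sequence of integers tending to infinity, and fix a nonprincipal
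ultrafilter on the set of indices $j$. We identify two sequences when they agree
on a set of the ultrafilter. Sequences in $\K$ and in $\C$ then form fields
${}^*\K\subset{}^*\C$. For $y=(y_j)\in{}^*\C$, set
\[
v(y)=\lim_j\frac{-\log|y_j|}{n_j}\in[-\infty,+\infty]\,,
\]
all limits being taken along the ultrafilter. Then
$V=\{y\in{}^*\K:v(y)\ge0\}$ is a valuation ring containing $\K$. For $T\ge0$, the
set $V_T=\{y\in{}^*\K:v(y)\ge T\}$ is an ideal of $V$. We usually omit the index
$j$ and write $n$ for $n_j$.

The \emph{size} of a finite family $\beta_1,\ldots,\beta_u\in{}^*\K$ is the limit
of $h(1:\beta_1:\cdots:\beta_u)/n$. A nonzero $y\in\K$ satisfies
$\log|y|\ge-[\K:\Q]h(y)$. Hence, if the family has size at most $S$, and if $\bw$
is a sequence in $\Z_\K^u$ with $\|\bw\|\le e^{S'n}$, then
\begin{equation}\label{eq:Liouville}
\sum_iw_i\beta_i=0\qquad\text{or}\qquad
v\Bigl(\sum_iw_i\beta_i\Bigr)\le[\K:\Q](S+S')\,.
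\end{equation}

Let $\mathbb F=\K(\bth)$. For $y=\sum\omega_e\otimes y_e\in\mathbb F\otimes_\K V$,
where the $\omega_e$ are linearly independent over $\K$, set
$v(y)=\min_ev(y_e)$. Thus $v(y)\ge T$ if and only if $y\in\mathbb F\otimes V_T$.

\begin{lem}\label{lem:gauss}
Assume that $\K$ is algebraically closed in $\mathbb F$. If
$y,y'\in\mathbb F\otimes V$ have finite valuation, then $v(yy')=v(y)+v(y')$.
\end{lem}

\begin{proof}
Dividing by elements of ${}^*\K$, we may assume that $v(y)=v(y')=0$. Let
$\mathbf k$ be the residue field of $V$. The extension $\mathbb F/\K$ is regular,
so $\mathbb F\otimes_\K\mathbf k$ is a domain. The images of $y$ and $y'$ in this
ring are nonzero, and so is their product.
\end{proof}

We also need a classical property of Hilbert functions.

\begin{lem}\label{lem:hilbert}
Let $N_0$ be a finite-dimensional subspace of a $\K[y_1,\ldots,y_D]$-module, and
set $N_k=\sum_{|i|\le k}y^iN_0$. Then, for $k\ge1$,
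\[
\dim N_k-\dim N_{k-1}\le\frac Dk\dim N_{k-1}\,.
\]
\end{lem}

\begin{proof}
Consider the symbols $y^ie$, where $e$ runs over an ordered basis of $N_0$. Order
them by degree, and then lexicographically. Call a symbol \emph{standard} if its
value is not in the span of the values of smaller symbols. The standard symbols
of degree at most $k$ give a basis of $N_k$, and a divisor of a standard symbol
is standard.

Fix $I\in\{1,\ldots,D\}$. As $y^ie$ runs over the standard symbols of degree $k$
and $1\le c\le i_I$, the symbols $y^iy_I^{-c}e$ are distinct, standard, and of
degree less than $k$. Thus the sum of the exponents $i_I$ is at most
$\dim N_{k-1}$. It remains to sum over $I$.
\end{proof}

\subsection{A count of dimensions}\label{sec:count}

Choose common data $(t_n)$, $\bal$, $\kappa$ for the coordinates of $\bet$. Let
$c$ be a positive integer such that $|\alpha_i|^c\le1/e$ for all $i$. We may
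assume that $t_{n,1}=3^{-n}$, and that the numbers $\alpha_i^{cn}$ are among the
$r$ coordinates of $t_n$. Choose $\kappa_0\ge c\sum_ih(\alpha_i)$ such that
$h(1:t_{n,1}:\cdots:t_{n,r})\le\kappa_0n$ for large $n$. Fix an integer
\begin{equation}\label{eq:A}
A>1+[\K:\Q]\bigl(3+(r+1)\kappa_0\bigr)\,,
\end{equation}
and set
\begin{equation}\label{eq:C}
R=12(A+1)(2A)^r\,,\qquad C=(2\kappa+3)AR\,.
\end{equation}
We prove Theorem~\ref{thm:sep} with this value of $C$. Put
\[
\Delta_1=(2\kappa+3)\Delta\qquad\text{and}\qquad k=R\Delta_1\,,
\]
so that $C\Delta=Ak$.

Assume that the conclusion fails for a sequence of pairs $(\bx,H)$ with
$H\to\infty$. We use Section~\ref{sec:val} with $n=\lceil\log H\rceil$, and we
regard $\bx$ and $t=(t_n)$ as points with coordinates in ${}^*\K$. Set
$y=t_1\bx$. The coordinates of $y$ lie in $V$ and form a family of size at most
$2$.

The element $\ell_e=t_1^{g+\kappa d}\Lambda_e(\bx)$ is a polynomial over $\K$ in
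$t_1$, in $y$ and in the $t_1^\kappa\eta_i$. It has degree at most $g$ in $y$,
and at most $d$ in the $t_1^\kappa\eta_i$. Since $0<v(t_1)<2$, our assumption
gives
\[
\min_ev(\ell_e)\le\Delta_1\qquad\text{and}\qquad
v\Bigl(\sum_e\omega_e\ell_e\Bigr)\ge Ak\,.
\]
Replace each $t_1^\kappa\eta_i$ with the sum that occurs in \eqref{eq:L} for
$T=Ak$. This turns $\ell_e$ into an element $\lambda_e\in V$ with
$v(\ell_e-\lambda_e)\ge Ak$. Hence
\begin{equation}\label{eq:lambda}
\min_ev(\lambda_e)\le\Delta_1\qquad\text{and}\qquad
v\Bigl(\sum_e\omega_e\lambda_e\Bigr)\ge Ak\,.
\end{equation}
In these sums we discard beforehand the terms for which $|m_{j,n}|/n$ tends to
infinity, since they have infinite valuation. The exponents $\nu_{j,n}$ are
bounded, and so they are constant along the ultrafilter.

Let $\mu_1,\ldots,\mu_{J'}\in V$ be the factors $c_{j,n}\bal^{m_{j,n}}$ that
occur. For $\rho\in\N^{J'}$, let $\varphi_\rho\in V$ be obtained from the product
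$\mu^\rho$ by reducing the exponent of each $\alpha_i$ modulo $cn$. Then
$\varphi_\rho\,\mu^{\rho'}$ is the product of $\varphi_{\rho+\rho'}$ with a
monomial in $t$. Moreover, every finite family of elements $\varphi_\rho$ has size
at most $\kappa_0$.

For integers $k',B\ge0$, let $\mathcal M(k',B)\subset V$ be the $\K[t]$-module
generated by the elements $y^i\varphi_\rho$ with $|i|\le k'$ and $|\rho|\le dB$.
For $B\ge1$, we have
\begin{equation}\label{eq:incl}
\lambda_e\,\mathcal M(k-g,B-1)\subset\mathcal M(k,B)\,.
\end{equation}
Let $F(k',B,T)$ be the dimension over $\K$ of the image of $\mathcal M(k',B)$ in
$V/V_T$. Finally, let $U_B\subset V$ be the $\K$-span of the elements
\begin{equation}\label{eq:gen}
y^i\,t^\nu\varphi_\rho\,,\qquad|i|\le k\,,\quad\nu\in\{0,\ldots,k-1\}^r\,,\quad
|\rho|\le dB\,.
\end{equation}

\begin{lem}\label{lem:count}
There exist $B\ge1$ and $T\ge Ak$ such that, with $u=\dim U_B$,
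\[
F(k,B,T)-F(k-g,B-1,T-\Delta_1)\le\frac u{3(A+1)}\,\cdot
\]
\end{lem}

\begin{proof}
The dimension of $U_B$ grows at most polynomially with $B$. Hence there is
$B\ge1$ such that $\dim U_B-\dim U_{B-1}\le u/R$.

Let $T\le2Ak$. Since $v(t_i)\ge1$ for all $i$, the image of $\mathcal M(k,B)$ in
$V/V_T$ is that of the sum of the $(2A)^r$ spaces $t^{k\nu}U_B$, with
$\nu\in\{0,\ldots,2A-1\}^r$. The same holds with $B-1$ in place of $B$. Therefore
\begin{gather}
F(k,B,T)\le(2A)^ru\,,\label{eq:F0}\\
F(k,B,T)-F(k,B-1,T)\le(2A)^ru/R\,.\label{eq:F1}
\end{gather}
Applying Lemma~\ref{lem:hilbert} $g$ times, and using $gD\le\Delta_1$, we get
\begin{equation}\label{eq:F2}
F(k,B-1,T)-F(k-g,B-1,T)\le\frac{2gD}k(2A)^ru\le2(2A)^ru/R\,.
\end{equation}
By \eqref{eq:F0}, one of the values $T=Ak+j\Delta_1$, $1\le j\le R$, satisfies
\[
F(k,B,T)-F(k,B,T-\Delta_1)\le(2A)^ru/R\,.
\]
Add this inequality to \eqref{eq:F1} and \eqref{eq:F2}, both taken at
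$T-\Delta_1$. The right-hand sides sum to $4(2A)^ru/R=u/(3(A+1))$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:sep}}

Take $B$, $T$ and $u$ as in Lemma~\ref{lem:count}, and set
$a=\lfloor u/(3(A+1))\rfloor$. The elements $1,t_1,\ldots,t_1^{k-1}$ of $U_B$ have
distinct valuations, so $u\ge k$ and $a\ge1$.

Let $\lambda=\sum_e\omega_e\otimes\lambda_e\in\mathbb F\otimes V$. By
\eqref{eq:incl}, multiplication by $\lambda$ induces an $\mathbb F$-linear map
from $\mathbb F\otimes\mathcal M(k-g,B-1)$ to the image of
$\mathbb F\otimes\mathcal M(k,B)$ in $\mathbb F\otimes(V/V_T)$. We have
$v(\lambda)\le\Delta_1$. By Lemma~\ref{lem:gauss}, the kernel of this map is
contained in $\mathbb F\otimes V_{T-\Delta_1}$. Its rank is thus at least
$F(k-g,B-1,T-\Delta_1)$. By Lemma~\ref{lem:count}, its cokernel is spanned by $a$
elements $q_1,\ldots,q_a\in V$.

Let $\beta_1,\ldots,\beta_u$ be a basis of $U_B$ chosen among the elements
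\eqref{eq:gen}. Write their classes in the cokernel in terms of the $q_j$, and
clear denominators. We get a nonzero $\delta\in\K[\bth]$ and an $a\times u$
matrix $\Phi$ over $\K[\bth]$ such that
\[
\delta\otimes\beta_i-\sum_{j=1}^a\Phi_{ji}\otimes q_j\ \in\
\lambda\,(\mathbb F\otimes V)+\mathbb F\otimes V_T\,.
\]
Apply the multiplication map $\mathbb F\otimes V\to{}^*\C$. By
\eqref{eq:lambda}, and since $T\ge Ak$, we obtain in ${}^*\C$ that
\begin{equation}\label{eq:key}
v\Bigl(\delta\beta_i-\sum_j\Phi_{ji}q_j\Bigr)\ge Ak\qquad(1\le i\le u)\,.
\end{equation}

The matrix $\Phi$ does not depend on $n$, and its entries are values at $1$ of
$E$-functions in $\K[[z]]$. We apply Proposition~\ref{prop:E} with $Q=e^{kn}$. It
provides a fixed nonzero subspace $W\subset\K^u$ and $u$ sequences of vectors
$\bw\in\Z_\K^u$, spanning $W$ for every large $n$, such that
\[
\|\bw\|\le e^{kn}\qquad\text{and}\qquad|\Phi\bw|\le e^{-Akn}\,.
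\]
For each of them, \eqref{eq:key} gives $v(\sum_iw_i\beta_i)\ge(A-1)k$. The family
$(\beta_i)$ has size at most $2k+rk\kappa_0+\kappa_0$. So \eqref{eq:Liouville} and
\eqref{eq:A} imply that $\sum_iw_i\beta_i=0$.

For a set of indices in the ultrafilter, the linear form with coefficients
$\beta_i$ therefore vanishes on $W$. Any fixed nonzero vector of $W$ now gives a
linear relation over $\K$ between $\beta_1,\ldots,\beta_u$. This is a
contradiction. \qed

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:disj}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:disj}]
Let $\theta_1,\ldots,\theta_p\in\E$ be linearly independent over $\Qb$, and let
$\eta_1,\ldots,\eta_p\in\LL$ be not all zero. Apply Theorem~\ref{thm:sep} with
$D=g=d=1$, $\omega_e=\theta_e$, $\Lambda_e=\eta_eX$, $\bx=1$ and $H$ large. We get
$\sum\theta_e\eta_e\ne0$.
\end{proof}

For part (ii) of Theorem~\ref{thm:main}, we need an inequality inside $\LL_0$.
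The idea of studying algebraic points that tend to the origin along an analytic
hypersurface is found in the work of Corvaja and Zannier \cite{CZ05}, where the
points are $S$-units.

\begin{prop}\label{prop:L0}
Let $\eta_1,\ldots,\eta_l\in\LL_0$. There is a constant $C'$ such that, for all
$H\ge2$ and all $\bx\in\Z^l$ with $|\bx|\le H$, either $\sum x_i\eta_i=0$ or
$|\sum x_i\eta_i|\ge H^{-C'}$.
\end{prop}

\begin{proof}
Write $\eta_i=3^{\kappa n}G_i(t_n)$. If the statement fails, there is a sequence
of pairs $(\bx,H)$ with $0<|\sum x_i\eta_i|=e^{-w}$ and $w/\log H\to\infty$. We
use Section~\ref{sec:val} with $n=\lfloor\sqrt{w\log H}\rfloor$, so that
$\log H=o(n)$ and $n=o(w)$. Every nonzero element of the field
$\K_1=\K(\bx)\subset{}^*\K$ then has size $0$ and valuation $0$. Let $\kappa_0$
denote the size of $t$.

The ring $\K\{X\}$ of convergent series in $X_1,\ldots,X_r$ with coefficients in
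$\K$ is Noetherian, by Weierstrass division; see \cite[\S45]{Na62}. Let
$(\mathcal A,\mathfrak m)$ be the localization of $\K_1\otimes_\K\K\{X\}$ at the
ideal $(X)$. Since $\K_1$ is finitely generated over $\K$, this local ring is
Noetherian. Its completion is $\K_1[[X]]$.

Elements outside $(X)$ take at $t$ a value of valuation $0$. So evaluation at $t$
defines a homomorphism $\mathcal A\to{}^*\C$, and it sends $\mathfrak m^T$ to
elements of valuation at least $T$. Let $\mathfrak p_0$ be its kernel, which is
prime. Let $\mathfrak p\subset\mathfrak m$ be the ideal of elements whose image
has infinite valuation. The element $\sum x_i\otimes G_i$ shows that
$\mathfrak p_0\subsetneq\mathfrak p$.

If $Q\in\K_1[X]$ has degree at most $N$, then $Q(t)$ has size at most
$\kappa_0N$. Hence
\begin{equation}\label{eq:Q}
Q(t)=0\qquad\text{or}\qquad v(Q(t))\le[\K:\Q]\kappa_0N\,.
\end{equation}
Set $\mathfrak q=\mathfrak p_0\cap\K_1[X]$ and $e=\dim\K_1[X]/\mathfrak q$. The
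ring $\mathcal A/\mathfrak q\mathcal A$ has the same completion as the
localization of $\K_1[X]/\mathfrak q$ at the origin, so it has dimension $e$.
Since $\mathfrak q\mathcal A\subset\mathfrak p_0\subsetneq\mathfrak p$, we get
$0\le\dim\mathcal A/\mathfrak p\le e-1$. By the Hilbert--Samuel theorem,
\[
\dim_{\K_1}\mathcal A/(\mathfrak p+\mathfrak m^T)=O(T^{e-1})\,.
\]
On the other hand, the polynomials of degree at most $N$ span modulo
$\mathfrak q$ a space of dimension at least $\binom{N+e}e$. Take $T=A'N$, where
$A'>[\K:\Q]\kappa_0$ is an integer and $N$ is large. We find a polynomial
$Q\notin\mathfrak q$ of degree at most $N$ in $\mathfrak p+\mathfrak m^T$. Then
$Q(t)\ne0$ and $v(Q(t))\ge A'N$, which contradicts \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $d$, finitely many polynomials can be absorbed in $C_2(d)$. We may thus
assume that $H=H(P)$ is large. We also assume that $P(\bxi)\ne0$.

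Choose a finite tuple $\bth$ in $\E$ such that the $\xi_i$ are algebraic over
$\Q(\bth,\bet)$, and a number field $\K$ adapted to $(\bth,\bet)$. Let $g$ be the
degree of $\K(\bth,\bet,\bxi)$ over $\K(\bth,\bet)$, and let
$\sigma_1,\ldots,\sigma_g$ be the complex embeddings of this extension. In a
fixed basis, multiplication by $\xi_i$ has matrix $M_i/\zeta$, where $\zeta\ne0$
and the entries of $M_i$ lie in $\K[\bth,\bet]$.

Let $\bx=(x_I)\in\Z^D$ be the vector of coefficients of $P$, where
$D=\binom{d+m}m$. As polynomials in $\bx$, we have
\begin{equation}\label{eq:norm}
\begin{split}
\mathcal N(\bx)&:=\zeta^{gd}\prod_{j=1}^g\sum_Ix_I\,\sigma_j(\bxi)^I\\
&=\det\Bigl(\sum_Ix_I\,\zeta^{d-|I|}M^I\Bigr)=\sum_e\omega_e\Lambda_e(\bx)\,.
\end{split}
\end{equation}
Here the $\omega_e\in\K[\bth]$ are linearly independent over $\K$, and the
$\Lambda_e$ are forms of degree $g$ whose coefficients have degree $O(d)$ in
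$\bet$. Moreover, for some $c(d)>0$,
\begin{equation}\label{eq:normbound}
0<|\mathcal N(\bx)|\le c(d)H^{g-1}|P(\bxi)|\,.
\end{equation}

We first prove (ii). Some $\Lambda_e(\bx)$ is nonzero. It is a linear combination
of fixed elements of $\LL_0$, with integer coefficients bounded by $H^g$. By
Proposition~\ref{prop:L0}, $|\Lambda_e(\bx)|\ge H^{-C''}$, where $C''\ge1$ depends
on $d$ but not on $P$. We apply Theorem~\ref{thm:sep} with $H^{C''}$ in place of
$H$, and we conclude by \eqref{eq:normbound}.

We now prove (i) when $m=t\ge1$. We claim that the forms $\Lambda_e$ have no
common zero in $\C^D\setminus\{0\}$. Otherwise, by the Nullstellensatz, they have
one whose coordinates are algebraic over $\K(\bet)$. By \eqref{eq:norm}, some
tuple $\sigma_j(\bxi)$ is then algebraically dependent over $\K(\bet)$. Since
$\sigma_j$ fixes this field, so is $\bxi$, contrary to our assumption.

By compactness and homogeneity, $\max_e|\Lambda_e|$ is therefore bounded below on
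$\Z^D\setminus\{0\}$ by a positive constant depending on $d$. So the hypothesis
in Theorem~\ref{thm:sep} holds for large $H$. As $\Delta=gD+O(d)=O(d^{\,t})$, the
result follows from \eqref{eq:normbound}.

It remains to treat the other cases of (i). If $t=0$, this is Liouville's
inequality. Otherwise, we may assume that $\xi_1,\ldots,\xi_t$ is a transcendence
basis of $\Q(\bxi)$. These numbers are algebraically independent over $\Q(\bet)$.
Let $g'$ be the degree of $\Q(\bxi)$ over $\Q(\xi_1,\ldots,\xi_t)$. Take the norm
of $P(\bxi)$ in this extension and clear denominators as in \eqref{eq:norm}. We
get a nonzero $P^*\in\Z[X_1,\ldots,X_t]$, of degree $O(d)$ and height at most
$c'(d)H^{g'}$, such that
\[
|P^*(\xi_1,\ldots,\xi_t)|\le c'(d)H^{g'-1}|P(\bxi)|\,.
\]
The previous case applies to $P^*$ and ends the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop:examples}}\label{sec:examples}

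We use repeatedly the following remark. A bounded number of elements of $\K$ of
height $O(n)$ form a small sequence once they are multiplied by $3^{-\kappa n}$,
provided that $\kappa$ is large enough.

\subsection{Proof of (a)}

Let $f$ be an $M$-function that is defined at $\alpha\in\Qb$. We may assume that
$0<|\alpha|<1$, since otherwise $f(\alpha)$ is algebraic. The series $f$ converges
near $0$ and its coefficients lie in a number field. By \cite[Prop.~4.1]{AF26},
after replacing $q$ with a power, $f$ is the first coordinate of a vector $F$ of
$M$-functions such that $F(z^q)=A(z)F(z)$, where the rational matrix $A$ is
defined and invertible at every point $\alpha^{q^k}$, $k\ge0$. Hence
\[
f(\alpha)=c_k\,F(\alpha^{q^k})\,,
\]
where $c_k$ is the first row of $(A(\alpha^{q^{k-1}})\cdots A(\alpha))^{-1}$. Its
entries have height $O(q^k)$.

As in \cite{AF23}, we treat these entries as new variables. Let $k$ be the least
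integer such that $|\alpha|^{q^k}\le e^{-n}$, so that $q^k=O(n)$. We can take
\[
t_n=(\alpha^{q^k},3^{-\kappa n}c_k)\qquad\text{and}\qquad
G=\sum_{i\ge1}X_iF_i(X_0)\,.
\]

\subsection{Proof of (b)}

We use the classical decomposition of a sequence at its special blocks. We may
assume that $(a_i)$ is not eventually periodic. Let $p(\ell)\le c\ell$ be the
number of its blocks of length $\ell$. Given $n$, choose $\ell\in[n,2n)$ such
that $p(\ell+1)-p(\ell)\le2c$.

A block of length $\ell$ is \emph{special} if it has at least two extensions to
the right. A position is special if a special block starts there. There are at
most $2c$ special blocks, and they have at most $4c$ extensions in all. Among
$p(\ell)+1$ consecutive positions, one is special, since otherwise the sequence
would be eventually periodic.

Call a \emph{link} the word read from a special position up to the next one, or
the word that precedes the first special position. A link starting at a special
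position is determined by the block of length $\ell+1$ at this position. So there
are at most $4c+1$ links, each of length $O(n)$. A link $w$ at position $i$
contributes $c_w\alpha^i$ to the series, where $c_w=\sum_jw_j\alpha^j$.

Suppose that a special block $u$ occurs at two positions $i\le i'\le i+\ell/2$.
By the theorem of Fine and Wilf, $i'-i$ is a multiple of the least period $\rho$
of $u$. Therefore
\[
\sum_{i\le j<i'}a_j\alpha^j=c'_u(\alpha^i-\alpha^{i'})\,,\qquad
c'_u=\frac1{1-\alpha^\rho}\sum_{j<\rho}u_j\alpha^j\,.
\]

Divide $\N$ into intervals of length $\lfloor\ell/2\rfloor$. From a special
position, jump to the last position of the same interval that carries the same
block, then follow one link, and repeat. At most $2c$ such steps start in each
interval. For every $T'$, some partial sum of length at least $T'n$ is thus a sum
of $O(T'+1)$ terms of the form $c_w\alpha^m$ or $\pm c'_u\alpha^m$.

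There are at most $6c+1$ numbers $c_w$ and $c'_u$. They have height $O(n)$ and do
not depend on $T'$. We take their products with $3^{-\kappa n}$ as the coordinates
of $t_n$, adding zeros if needed. Then \eqref{eq:L} holds when $T'$ is large
enough in terms of $T$.

\subsection{Proof of (c)}

The number $s_n=\sum_{u_k\le n}c_k\alpha^{u_k}$ has height $O(n)$. Take
$t_n=(3^{-n},3^{-\kappa n}s_n)$. For every $T'$, the number of indices $k$ with
$n<u_k\le T'n$ is bounded, and they satisfy $h(c_k)=o(n)$. Since
$|c_k|\le e^{o(u_k)}$, the remaining terms have sum at most $e^{-Tn}$ in modulus
when $T'$ is large enough.

\subsection{Proof of (d)}

There is a constant $c$ such that, for every $n$, the sequence $(a_i)$ is a
concatenation $w_0w_1w_2\cdots$ of words taken from a list of at most $c$ words,
with lengths between $4n$ and $cn$. In the linearly recurrent case, take the
return words to a suitable prefix \cite{DHS99}. In the automatic case, $(a_i)$ is
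a coding of a fixed point of a uniform morphism \cite[Thm.~6.3.2]{AS03}, and we
take the coded images of the letters under a power of this morphism. In this
second case, the order in which the words of the list are used does not depend
on $n$.

Let $u_i=p_i/q_i=[0;w_i]$, let $q'_i$ be the denominator of the preceding
convergent, and set $s_i=q'_i/q_i$. The numbers $x_i=[0;w_iw_{i+1}\cdots]$ satisfy
\[
x_i-u_i=\frac{\epsilon_i\,x_{i+1}}{1+s_ix_{i+1}}\,,\qquad
\epsilon_i=\pm q_i^{-2}\,.
\]
Set $e_i=(1+s_iu_{i+1})^{-1}$, $\rho_0=1$, $\rho_{i+1}=s_ie_i$ and
$y_i=\rho_i(x_i-u_i)$. Then
\[
y_i=\frac{A_i+B_iy_{i+1}}{1+y_{i+1}}\,,\qquad
A_i=\rho_i\epsilon_ie_iu_{i+1}\,,\quad B_i=\rho_i\epsilon_i/s_i\,.
\]
The rational numbers $A_i$ and $B_i$ have height $O(n)$. The partial quotients
are bounded, so $A_i$, $B_i$ and $y_i$ are $O(2^{-4n})$. For $i\ge1$, the pair
$(A_i,B_i)$ depends only on $(w_{i-1},w_i,w_{i+1})$.

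Introduce a pair of variables $(A,B)$ for each triple of words in the list, and
one more pair for $i=0$. When $|A|,|B|\le1/10$, the map $y\mapsto(A+By)/(1+y)$
sends the disk $|y|\le1/4$ into itself, with Lipschitz constant at most $1/2$.
The successive compositions, evaluated at $0$, thus converge uniformly on the
polydisk of radius $1/10$. They are power series with integer coefficients. So is
their limit $G_n$, whose coefficients of degree $j$ are bounded by $10^j$. For
large $n$, the value of $G_n$ at the actual pairs $(A_i,B_i)$ is $x_0-u_0$.

Let $t_n$ consist of $3^{-n}$, of $3^{-n}u_0$ and of these pairs, and take
$\kappa=1$. Truncating $G_n$ gives \eqref{eq:L}. In the automatic case, $G_n$ does
not depend on $n$, so that $x_0\in\LL_0$. \qed

\section{Mahler's classification}\label{sec:class}

For $\xi\in\C$, let $w_d(\xi)$ be the supremum of the exponents $w$ such that
$0<|P(\xi)|<H(P)^{-w}$ for infinitely many $P\in\Z[X]$ of degree at most $d$. A
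transcendental number is an $S$-number when $w_d(\xi)=O(d)$, a $U$-number when
some $w_d(\xi)$ is infinite, and a $T$-number otherwise. The case $m=1$ of
Theorem~\ref{thm:main} reads as follows.

\begin{coro}\label{coro:class}
Let $\bet$ be a finite tuple in $\LL$, and let $\xi$ be algebraic over
$\Q(\E,\bet)$.
\begin{itemize}
\item[\rm(i)] If $\xi$ is transcendental over $\Q(\bet)$, it is an $S$-number.
\item[\rm(ii)] If the coordinates of $\bet$ lie in $\LL_0$, then $\xi$ is not a
$U$-number.
\end{itemize}
\end{coro}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
By Proposition~\ref{prop:examples}, $\eta\in\LL$. By Theorem~\ref{thm:disj}, the
powers of $\theta$ are linearly independent over $\LL$. Hence $\theta+\eta$ is
transcendental over $\Q(\eta)$, and Corollary~\ref{coro:class} applies.
\end{proof}

With $\bet$ empty, part (i) contains the half of the conjecture of \cite{AF25}
that concerns $\E$. The assumption in (i) cannot be dropped, since $\LL$ contains
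Liouville numbers. We do not prove the other half of that conjecture. For a
transcendental number that is algebraic over $\M$, our method only shows that it
is an $S$-number or a $T$-number.

\section{Concluding remarks}\label{sec:last}

\subsection{An application: expansions of numbers algebraic over $\E$}

Two well-known theorems on algebraic numbers extend to the algebraic closure of
$\Q(\E)$.

\begin{coro}
Let $\xi$ be a real number that is algebraic over $\Q(\E)$. If its continued
fraction expansion is infinite and is automatic or linearly recurrent, then $\xi$
is quadratic. If its expansion in some integer base has linear complexity, then
$\xi$ is rational.
\end{coro}

\begin{proof}
In both cases $\xi\in\LL$. Its powers are linearly dependent over $\E$, and hence
over $\Qb$ by Theorem~\ref{thm:disj}. So $\xi$ is algebraic. Automatic and linearly
recurrent sequences have linear complexity. By Bugeaud \cite{Bu13}, this is
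impossible for the continued fraction of an algebraic number of degree at least
$3$. By Adamczewski and Bugeaud \cite{AB07}, it is impossible for the digits of an
algebraic irrational number.
\end{proof}

\begin{ex*}
Let $\eta_1=\sum10^{-n!}$, let $\eta_2=[0;1,2,2,1,2,1,1,2,\ldots]$ be the
Thue--Morse continued fraction, and let $\eta_3=\prod(1-3^{-2^n})$. The numbers
$e$ and $e^{\sqrt2}$ are algebraically independent over $\Q$, and hence over
$\LL$. So are
\[
\xi_1=\sqrt{e+\eta_1}\qquad\text{and}\qquad\xi_2=\eta_2\,e^{\sqrt2}+\eta_3\,.
\]
By Theorem~\ref{thm:main}, $|P(\xi_1,\xi_2)|\ge C_2(d)H(P)^{-C_1d^2}$ for every
nonzero $P\in\Z[X_1,X_2]$ of degree at most $d$.
\end{ex*}

\subsection{Effectivity}

The constant $C$ of Theorem~\ref{thm:sep} is given by \eqref{eq:A} and
\eqref{eq:C}. It depends on the $E$-functions only through the degree of $\K$,
and not through the orders of their differential equations. The constant $C_1$ in
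Theorem~\ref{thm:main} can be computed from $C$ and from the degrees that occur
in the norms of Section~\ref{sec:main}. By contrast, the use of an ultrafilter
leaves $C_2(d)$ ineffective, as well as the exponent $C(d)$ in part (ii).

\begin{thebibliography}{DHS99}

\bibitem[AB07]{AB07} B.~Adamczewski and Y.~Bugeaud, \emph{On the complexity of
algebraic numbers I. Expansions in integer bases}, Ann. of Math. \textbf{165}
(2007), 547--565.

\bibitem[AF23]{AF23} B.~Adamczewski and C.~Faverjon, \emph{A new proof of
Nishioka's theorem in Mahler's method}, C. R. Math. Acad. Sci. Paris
\textbf{361} (2023), 1011--1028.

\bibitem[AF25]{AF25} B.~Adamczewski and C.~Faverjon, \emph{Algebraic independence
measures for values of $E$-functions and $M$-functions}, arXiv:2502.09999.

\bibitem[AF26a]{AF26} B.~Adamczewski and C.~Faverjon, \emph{A Liouville-type
inequality for values of Mahler $M$-functions}, arXiv:2604.08208.

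\bibitem[AF26b]{AF26b} B.~Adamczewski and C.~Faverjon, \emph{Linear disjointness
and values of Mahler $M$-functions}, arXiv:2611.12396.

\bibitem[AS03]{AS03} J.-P.~Allouche and J.~Shallit, \emph{Automatic sequences},
Cambridge University Press, 2003.

\bibitem[An00]{An00} Y.~Andr\'e, \emph{S\'eries Gevrey de type arithm\'etique I.
Th\'eor\`emes de puret\'e et de dualit\'e}, Ann. of Math. \textbf{151} (2000),
705--740.

\bibitem[Bu13]{Bu13} Y.~Bugeaud, \emph{Automatic continued fractions are
transcendental or quadratic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013),
1005--1022.

\bibitem[Ch84]{Ch84} G.~V.~Chudnovsky, \emph{On some applications of Diophantine
approximations}, Proc. Nat. Acad. Sci. U.S.A. \textbf{81} (1984), 1926--1930.

\bibitem[CZ05]{CZ05} P.~Corvaja and U.~Zannier, \emph{$S$-unit points on analytic
hypersurfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{38} (2005), 76--92.

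\bibitem[DHS99]{DHS99} F.~Durand, B.~Host and C.~Skau, \emph{Substitutional
dynamical systems, Bratteli diagrams and dimension groups}, Ergodic Theory Dynam.
Systems \textbf{19} (1999), 953--993.

\bibitem[FW94]{FW94} G.~Faltings and G.~W\"ustholz, \emph{Diophantine
approximations on projective spaces}, Invent. Math. \textbf{116} (1994),
109--138.

\bibitem[FR23]{FR23} S.~Fischler and T.~Rivoal, \emph{Rational approximations to
values of $E$-functions}, arXiv:2312.12043.

\bibitem[FR24]{FR24} S.~Fischler and T.~Rivoal, \emph{Values of $E$-functions are
not Liouville numbers}, J. \'Ec. polytech. Math. \textbf{11} (2024), 1--18.

\bibitem[Na62]{Na62} M.~Nagata, \emph{Local rings}, Interscience, 1962.

\bibitem[Sh89]{Sh89} A.~B.~Shidlovskii, \emph{Transcendental numbers}, de Gruyter
Studies in Mathematics \textbf{12}, 1989.

\bibitem[Zu95]{Zu95} W.~Zudilin, \emph{On rational approximations of values of a
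certain class of entire functions}, Sb. Math. \textbf{186} (1995), 555--590.

\end{thebibliography}

\end{document}
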